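# Positive elements of surface group algebras need not be sums of hermitian squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** Netzer and Thom conjectured that an element of the group algebra of a surface group which is positive in all finite-dimensional unitary representations is a sum of hermitian squares. We disprove this for every closed surface of negative Euler characteristic. The counterexamples are positive in all unitary representations, and they remain counterexamples in every larger group.

## 1. Introduction

Let $G$ be a group. A hermitian matrix $P$ over $\mathbb CG$ is *positive* if $\theta(P)\ge0$ for every unitary representation $\theta$ of $G$. It is a *sum of squares* if $P=F^*F$ for a rectangular matrix $F$ over $\mathbb CG$. We say that $G$ has the *SOS property* if every positive element of $\mathbb CG$ is a sum of squares. Savchuk and Schmüdgen [SS, Problem 5] asked which groups have this property.

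**Previous results.**

* Free groups have the property (Schmüdgen, McCullough [Mc], Bakonyi–Timotin [BT]), and so do virtually free groups (see [NT, §6]). Jindal, Klep, Levenson and McCullough [JKLM] recently proved the operator-valued version, with sharp degree bounds, for free products of a free group and finitely many finite groups.
* The group $\mathbb Z^2$ has the property (Scheiderer [S2]). Dritschel, Klep, McCullough and Volčič [DKMV, Theorem 1.1] proved that every positive matrix over $\mathbb C\mathbb Z^2$ is a sum of squares.
* The property fails for $\mathbb Z^3$ (Scheiderer [S1]). It also fails for $F_2\times F_2$ and for similar direct products of free products (Mehta–Slofstra–Zhao [MSZ]). All these groups contain $\mathbb Z^2$.

Netzer and Thom [NT, Conjecture 6.3] conjectured that, for a surface group $G$, every hermitian element of $\mathbb CG$ which is positive in every finite-dimensional unitary representation is a sum of squares. To my knowledge the conjecture was open for every closed hyperbolic surface. We show that it fails for all of them.

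**Theorem A.** *Suppose that $G$ contains the fundamental group of a closed surface of negative Euler characteristic. Then there is $p=p^*\in\mathbb RG$ which is positive in every unitary representation of $G$ but is not a sum of squares in $\mathbb CG$.*

**Corollary B.**

1. *The fundamental group of a closed surface $\Sigma$ has the SOS property if and only if $\chi(\Sigma)\ge0$.*
2. *A finitely generated Fuchsian group, or a word-hyperbolic Coxeter group, has the SOS property if and only if it is virtually free.*
3. *No fundamental group of a closed hyperbolic 3-manifold has the SOS property.*

Krein's extension theorem for positive definite functions, which generalizes to free groups [BT], fails for surface groups in a strong form.

**Corollary C.** *For $G$ as in Theorem A there is a finite set $D\subset G$ with the following property. For every finite $D'\subset G$ with $D\subset D'^{-1}D'$, there is a function $\varphi$ on $D'^{-1}D'$ such that $(\varphi(g^{-1}g'))_{g,g'\in D'}\ge0$, but $\varphi|_D$ has no positive definite extension to $G$.*

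**Method and credits.** We treat the problem as a positive completion problem. Tarcsay and Titkos [TT], who build on work of Sebestyén, show that a partially defined positive operator has a positive extension exactly when its mixed terms obey a Schwarz-type bound. Their proof passes through an auxiliary Hilbert space, which inherits the action of the algebra when the domain is a left ideal. Two of our steps resemble these ideas, uniformly over all unitary representations: the auxiliary space in Lemma 1, and the domination of mixed terms in Proposition 4.

The form to be completed is the cup product on cocycles twisted by a Fuchsian representation. Its definiteness is classical for finite-dimensional coefficients (Eichler–Shimura theory; compare Meyer [Me]). We prove the version we need by a Maslov index argument. The completed form has a zero at which the Lagrange multiplier of the surface relation has infinite rank. For a sum of squares this multiplier would have finite rank.

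The zero is constructed by Thurston's bending (see [JM]), together with the classical fact that Cauchy matrices intertwine rational multiplication operators up to finite rank. The proof of Theorem A is self-contained. It uses compactness, so it does not list the coefficients of $p$.

**Notation.** Inner products are linear in the first variable. Let $\mathbb F$ be the free group on $\mathcal S=\{a_1,b_1,a_2,b_2\}$. Put $[a,b]=aba^{-1}b^{-1}$ and
$$w=[a_1,b_1][a_2,b_2],\qquad \Gamma=\langle\mathcal S\mid w\rangle .$$
Representations of $\Gamma$ are also regarded as representations of $\mathbb F$. The letter $\theta$ always denotes a unitary representation on a Hilbert space $L$.

## 2. A uniform completion lemma

The following is an equivariant version of Finsler's lemma.

**Lemma 1.** *Let $P=P^*\in M_n(\mathbb C\Gamma)$, and let $r_1,r_2,\dots$ be rows in $(\mathbb C\Gamma)^n$. Suppose that $\langle\theta(P)\xi,\xi\rangle>0$ for every unitary representation $\theta$ of $\Gamma$ and every nonzero $\xi\in L^n$ with $\theta(r_j)\xi=0$ for all $j$. Then there is an integer $m\ge 1$ such that, for all $\theta$ and all $\xi\in L^n$,*
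$$\langle\theta(P)\xi,\xi\rangle+m\sum_{j\le m}\|\theta(r_j)\xi\|^2\ge\|\xi\|^2/m .$$

*Proof.* Otherwise, for each $m$ choose $\theta_m$ and a unit vector $\xi_m$ violating the inequality. Then $\theta_m(r_j)\xi_m\to0$ for each $j$, and $\limsup\langle\theta_m(P)\xi_m,\xi_m\rangle\le0$.

Along a subsequence, the forms $(u,u')\mapsto\langle\theta_m(u)\xi_m,\theta_m(u')\xi_m\rangle$ on the space of rows converge pointwise. The limit is positive semidefinite and invariant under left multiplication by $\Gamma$. Dividing by its null space and completing gives a unitary representation $\theta$. The classes of the standard rows form a unit vector $\xi\in L^n$ with $\theta(r_j)\xi=0$ for all $j$ and $\langle\theta(P)\xi,\xi\rangle\le0$. This is a contradiction. ∎

## 3. The area form

An *indefinite representation* on a Hilbert space $K$ is a pair $(\rho,J)$, where $J$ is bounded, invertible and self-adjoint, and $\rho:\Gamma\to GL(K)$ is a homomorphism with $\rho(g)^*J\rho(g)=J$.

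Given such a pair and a unitary representation $\theta$ of $\mathbb F$, let $E$ be the Hilbert space of Hilbert–Schmidt operators $K\to L$. Put
$$gX=\theta(g)X\rho(g)^{-1},\qquad \omega(X,X')=\operatorname{Im}\operatorname{tr}(XJ^{-1}X'^*).$$
Then $\omega$ is a real alternating form, invariant under $\mathbb F$. Write $\xi\otimes k$ for the operator $k'\mapsto\langle Jk',k\rangle\xi$. We have
$$g(\xi\otimes k)=\theta(g)\xi\otimes\rho(g)k,\qquad \omega(X,\xi\otimes k)=\operatorname{Im}\langle Xk,\xi\rangle. \tag{1}$$

Let $\mathcal G=E\times\mathbb R\times\mathbb F$ be the semidirect product of the Heisenberg group of $E$ with $\mathbb F$:
$$(X,t,g)(X',t',g')=\big(X+gX',\ t+t'+\omega(X,gX'),\ gg'\big).$$
A *cochain* $\beta=(\beta_s)\in E^{\mathcal S}$ determines a homomorphism $\mathbb F\to\mathcal G$ by $s\mapsto(\beta_s,0,s)$. Let $\beta(g)$ be the first coordinate of the image of $g$, so that
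$$\beta(gg')=\beta(g)+g\beta(g').$$
Define the *area* $Q(\beta)$ by requiring that the image of $w$ be $(\beta(w),Q(\beta),w)$. Explicitly, write $w=s_1\cdots s_8$ with $s_i\in\mathcal S^{\pm1}$, and put $X_i=s_1\cdots s_{i-1}\beta(s_i)$. Then
$$\beta(w)=\sum_iX_i,\qquad Q(\beta)=\sum_{i<j}\omega(X_i,X_j). \tag{2}$$

Define $d:E\to E^{\mathcal S}$ by $(d\eta)_s=s\eta-\eta$, and let $d^*$ be its Hilbert space adjoint. Then $(d\eta)(g)=g\eta-\eta$ for all $g$. Conjugation by $(\eta,0,1)$ sends $(X,t,g)$ to
$$\big(X-(g\eta-\eta),\ t+\omega(\eta+g\eta,X)-\omega(\eta,g\eta),\ g\big).$$
Central factors cancel in commutators. Therefore
$$Q(\beta-d\eta)=Q(\beta)+\omega(\eta+w\eta,\beta(w))-\omega(\eta,w\eta). \tag{3}$$

Call $(\rho,J)$ **coercive** if there is $m>0$ such that, for every unitary representation $\theta$ *of $\Gamma$* and every cochain $\beta$,
$$Q(\beta)+m\|\beta(w)\|^2+m\|d^*\beta\|^2\ge\|\beta\|^2/m. \tag{4}$$

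**Lemma 2.** *Let $(\rho_\infty,J_\infty)$ be coercive on $\mathbb C^2$. There is $\varepsilon>0$ with the following property. If $U$ is a unitary representation of $\Gamma$ on $K_1$, then an indefinite representation $(\rho,J)$ on $\mathbb C^2\otimes K_1$ is coercive whenever*
$$\|J-J_\infty\otimes1\|<\varepsilon,\qquad \|\rho(s)-\rho_\infty(s)\otimes U(s)\|<\varepsilon\quad(s\in\mathcal S).$$

*Proof.* Hilbert–Schmidt operators $\mathbb C^2\otimes K_1\to L$ are the same as operators from $\mathbb C^2$ to the space of Hilbert–Schmidt operators $K_1\to L$. The latter space is a unitary representation of $\Gamma$. Hence $(\rho_\infty\otimes U,J_\infty\otimes1)$ satisfies (4) with the same $m$ as $(\rho_\infty,J_\infty)$.

By (2), a perturbation of size $\varepsilon$ changes the left side of (4) by $O(\varepsilon)\|\beta\|^2$, uniformly in $\theta$ and $U$. For small $\varepsilon$, (4) therefore holds with $2m$ in place of $m$. ∎

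We use the Pauli matrices
$$\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\sigma_2=\begin{pmatrix}0&-i\\i&0\end{pmatrix},\qquad\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
Put
$$A_\infty=\tfrac13(5+4\sigma_2),\quad B_\infty=\tfrac13(5+4\sigma_1),\quad c_\infty=[A_\infty,B_\infty],\quad r_\infty=c_\infty-c_\infty^{-1}.$$
Both $A_\infty$ and $B_\infty$ have eigenvalues $3$ and $1/3$, and $\operatorname{tr}A_\infty B_\infty=50/9$. Fricke's trace identity gives $\operatorname{tr}c_\infty=-862/81<-2$. Thus $\det r_\infty=4-(\operatorname{tr}c_\infty)^2<0$. Since $r_\infty$ commutes with $c_\infty$, the assignment
$$\rho_\infty:(a_1,b_1,a_2,b_2)\mapsto(A_\infty,\ B_\infty,\ r_\infty B_\infty r_\infty^{-1},\ r_\infty A_\infty r_\infty^{-1})$$
defines a representation of $\Gamma$.

All these matrices preserve the real plane $V=\{(z,\bar z):z\in\mathbb C\}$. On $V$ we have $\langle\sigma_3k',k\rangle=i\,\Omega(k,k')$, where $\Omega$ is a nonzero real alternating form. Since $\rho_\infty(\Gamma)\subset SL(V)$, the pairs $(\rho_\infty,\pm\sigma_3)$ are indefinite representations.

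**Lemma 3.** *For one choice of sign, $(\rho_\infty,\pm\sigma_3)$ is coercive.*

*Proof.* Take $J=\sigma_3$, and let $\theta$ be a unitary representation of $\Gamma$. We show that on cochains with $\beta(w)=0$, the form $Q$ is semidefinite, with a sign independent of $\theta$, and vanishes only on $dE$.

This suffices. Replacing $J$ by $-J$ changes the sign of $Q$, and $dE\cap\ker d^*=0$. Moreover $E^{\mathcal S}=L^8$, and $Q(\beta)$, $\beta(w)$ and $d^*\beta$ are given by fixed matrices over $\mathbb C\Gamma$. So Lemma 1 yields (4).

*Lines and lifts.* By (1), $E=L\otimes_{\mathbb R}V$ and
$$\omega(\xi\otimes k,\xi'\otimes k')=\Omega(k,k')\operatorname{Re}\langle\xi,\xi'\rangle\qquad(k,k'\in V).$$
For $p\in E$ and $0\ne\zeta\in V$, call $\ell=p+L\otimes\zeta$ a *line* of direction $\zeta$. Two lines with independent directions meet in exactly one point. The *lifts* of $\ell$ are the sets
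$$\{(p+X,\ t+\omega(p,X)):X\in L\otimes\zeta\},\qquad t\in\mathbb R.$$
They are left cosets of the subgroup $(L\otimes\zeta)\times\{0\}$ of the Heisenberg group, and they partition $\ell\times\mathbb R$.

Here we may replace $\mathbb F$ by $\Gamma$ in the definition of $\mathcal G$. This group acts on $E\times\mathbb R$ by the first two coordinates of its multiplication law, and it maps lifts to lifts.

*Splitting the area.* Suppose that $\beta(w)=0$. Then $\Gamma$ acts affinely on $E$ by $g\star X=gX+\beta(g)$.

If $|\operatorname{tr}\rho_\infty(g)|>2$, then $g$ acts on $E\cong L\oplus L$ as $\mu\theta(g)\oplus\mu^{-1}\theta(g)$ with $|\mu|\ne1$. So its affine action has a unique fixed point $p_g$. Put
$$\tilde g=(p_g,0,1)(0,0,g)(p_g,0,1)^{-1}.$$
This is the unique element of the form $(\beta(g),t,g)$ that fixes $\{p_g\}\times\mathbb R$ pointwise. It preserves each lift of $p_g+L\otimes\zeta$ whenever $\zeta$ is an eigenvector of $\rho_\infty(g)$.

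Fix $i\in\{1,2\}$, and set $g_1=a_i$, $g_2=b_ia_i^{-1}b_i^{-1}$ and $g_3=g_1g_2$. By the uniqueness just noted, the commutator of $(\beta_{a_i},0,a_i)$ and $(\beta_{b_i},0,b_i)$ equals $\tilde g_1\tilde g_2$. Define $Q_i\in\mathbb R$ by
$$\tilde g_1\tilde g_2=(0,Q_i,1)\,\tilde g_3 .$$
The elements $\tilde g_3$ for $i=1$ and $i=2$ are mutually inverse. Hence $Q(\beta)=Q_1+Q_2$.

*Computing $Q_i$.* On $V$, the elements $g_1,g_2$ have eigenvalues $3^{\pm1}$, while $g_3$ has negative eigenvalues $\mu^{\pm1}$. Hence no two of the three have a common eigenvector. Choose $\zeta_1,\zeta_2\in V$ with $g_j\zeta_j=3\zeta_j$, scaled so that $\zeta=\zeta_1+\zeta_2$ satisfies $g_3\zeta=\mu\zeta$.

In the basis $\zeta_1,\zeta_2$, both $g_1$ and $g_2$ are triangular. Reading off the first coordinate of $g_2\zeta$ and the second coordinate of $\mu g_1^{-1}\zeta$ gives
$$g_2\zeta=\mu g_1^{-1}\zeta=\tfrac13(\zeta_1+9\mu\zeta_2).$$

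Let $\ell_j=p_{g_j}+L\otimes\zeta_j$ for $j=1,2$. Let $\ell=p_{g_3}+L\otimes\zeta$ and $\ell'=g_2\star\ell$, so that $g_1\star\ell'=\ell$. Conjugating by a translation does not change $Q_i$, so we may assume $\ell_1\cap\ell_2=\{0\}$. Then the lifts of $\ell_j$ are the sets $\ell_j\times\{t\}$, and $\tilde g_j$ preserves each of them.

Let $\lambda$ be a lift of a line through $u\otimes\zeta_1$ with direction $\zeta_1+\kappa\zeta_2$, where $\kappa\ne0$. Let $t_j(\lambda)$ be the real coordinate of the point of $\lambda$ over $\ell_j$. The definition of a lift gives
$$t_1(\lambda)-t_2(\lambda)=\kappa\,\Omega(\zeta_1,\zeta_2)\|u\|^2 .$$

Now let $\lambda$ be a lift of $\ell$, and put $\lambda'=\tilde g_2\lambda$. Then $\tilde g_1\lambda'$ is $\lambda$ raised by $Q_i$. Thus $t_2(\lambda')=t_2(\lambda)$ and $t_1(\lambda')=t_1(\lambda)+Q_i$. If $\ell$ and $\ell'$ meet $\ell_1$ at $u\otimes\zeta_1$ and $u'\otimes\zeta_1$, we obtain
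$$Q_i=-\Omega(\zeta_1,\zeta_2)\big(\|u\|^2+9|\mu|\,\|u'\|^2\big).$$

The matrix $r_\infty(\sigma_1+\sigma_2)$ preserves $V$ and has positive determinant. It conjugates $(\rho_\infty(a_1),\rho_\infty(b_1))$ to $(\rho_\infty(a_2),\rho_\infty(b_2))$. So the sign of $\Omega(\zeta_1,\zeta_2)$ is the same for $i=1$ and $i=2$, and $Q$ is semidefinite.

*The equality case.* If $Q_i=0$, then $0\in\ell\cap\ell'$. Consequently $g_2\star0\in\ell_2\cap\ell'=\{0\}$ and $g_1\star0\in\ell_1\cap\ell=\{0\}$. Hence $p_{g_1}=p_{g_2}=p_{g_3}$. Since $p_{g_2}=b_i\star p_{g_1}$, the point $p_{[a_i,b_i]}$ is fixed by both $a_i$ and $b_i$.

This point is the same for $i=1$ and $i=2$. So if $Q(\beta)=0$, the affine action has a global fixed point, which means $\beta\in dE$. ∎

## 4. A criterion

**Proposition 4.** *Let $\pi$ be a unitary representation of $\Gamma$ on $H$, and let $(\rho,J)$ be coercive on $K$. Let $\mathcal C:H\to K$ be Hilbert–Schmidt, and let $N\subset K$ be an algebraically finitely generated $\mathbb C\Gamma$-submodule. Assume:*

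* **(a)** *For each $s\in\mathcal S$, the operator $\rho(s)\mathcal C-\mathcal C\pi(s)$ has finite rank, and its range lies in $N$.*
* **(b)** *Every equivariant linear map, bounded or not, from $N$ to a unitary representation of $\Gamma$ is zero.*
* **(c)** *The operator $Y=\mathcal C^*J\mathcal C$ has infinite rank, and no nonzero compact operator commutes with $\pi(\Gamma)$.*

*Then some positive matrix over $\mathbb C\Gamma$ is not a sum of squares.*

*Proof.* **Step 1: a family of cochains.** Put $e=\mathcal C^*J:K\to H$, so that $eJ^{-1}e^*=Y$. For $\theta=\pi$, assumption (a) gives
$$(de)_s=\big(\rho(s)\mathcal C\pi(s)^{-1}-\mathcal C\big)^*J=\sum_{i=1}^{n'}v_i\otimes k_{s,i}$$
with $v_i\in H$ and $k_{s,i}\in N$. For any unitary representation $\theta$ of $\mathbb F$ and any $\xi\in L^{n'}$, define
$$\beta^\xi_s=\sum_i\xi_i\otimes k_{s,i}.$$
For each $g\in\mathbb F$, the value $\beta^\xi(g)$ is a finite sum of terms $\pm\theta(g')\xi_i\otimes\rho(g')k_{s,i}$. The list of terms does not depend on $\theta$ or $\xi$.

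Choose a finite-dimensional subspace of $N$ which generates $N$ and contains the vectors $\rho(g')k_{s,i}$ occurring for $g=w$. Let $k=(k_1,\dots,k_n)$ be a basis of it. There is a matrix $R$ over $\mathbb C\mathbb F$ such that
$$\beta^\xi(w)=\sum_j(\theta(R)\xi)_j\otimes k_j. \tag{5}$$
For $\theta=\pi$ we have $\beta^v(w)=(de)(w)=0$. Hence $\pi(R)v=0$.

**Step 2: finitely many relations.** The rows $r\in(\mathbb C\Gamma)^n$ with $\rho(r)k=0$ form a space of countable dimension. By (b), no nonzero tuple in a unitary representation of $\Gamma$ satisfies all these relations. Apply Lemma 1 with $P=0$, rescale, and lift to $\mathbb F$. We obtain a finite matrix $S$ over $\mathbb C\mathbb F$ such that
$$\rho(S)k=0,\qquad \|\theta(S)\xi'\|\ge\|\xi'\|\quad(\xi'\in L^n) \tag{6}$$
for every unitary representation $\theta$ of $\Gamma$.

Write $S_{lj}=\sum_gS_{lj}(g)g$. For a cochain $\beta$, put
$$\Lambda(\beta)_l=\sum_{j,g}S_{lj}(g)\,\beta(g)\rho(g)k_j .$$
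Since $(d\eta)(g)\rho(g)=\theta(g)\eta-\eta\rho(g)$ and $\rho(S)k=0$, we have
$$\Lambda(d\eta)=\theta(S)(\eta k),\qquad\text{where }\eta k=(\eta k_j)_j. \tag{7}$$
Also $\Lambda(\beta^\xi)=\theta(M)\xi$ for a fixed matrix $M$ over $\mathbb C\mathbb F$. In particular, $\pi(S)(ek)=\pi(M)v$.

Choose $C$, independent of $\theta$, such that $\|\Lambda(\beta)\|\le C\|\beta\|$ and $\|\beta^\xi(w)\|\le C\|\theta(R)\xi\|$.

**Step 3: the positive completion.** With $m$ as in (4), put $t=2mC^2+1$ and
$$\Phi_\theta(\xi,\xi')=Q(\beta^\xi)+2\operatorname{Im}\langle\xi',\theta(R)\xi\rangle+t\|\theta(R)\xi\|^2+t\|\theta(S)\xi'-\theta(M)\xi\|^2 .$$
By (1) and (2), this is the quadratic form of $\theta(P)$ for a fixed hermitian matrix $P$ over $\mathbb C\mathbb F$. We claim that the image of $P$ over $\mathbb C\Gamma$ is positive.

Let $\theta$ be a unitary representation of $\Gamma$. Abbreviate
$$x=\|\theta(R)\xi\|,\qquad y=\|\theta(S)\xi'-\theta(M)\xi\|.$$
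Given $\delta>0$, choose $\eta\in E$ such that $\gamma=\beta^\xi-d\eta$ satisfies $\|d^*\gamma\|^2\le\delta$. This is possible because $d\eta$ can approximate the orthogonal projection of $\beta^\xi$ onto $\overline{dE}$.

Since $w$ acts trivially on $E$, we have $\gamma(w)=\beta^\xi(w)$. Formulas (1), (3) and (5) give
$$Q(\beta^\xi)+2\operatorname{Im}\langle\xi',\theta(R)\xi\rangle=Q(\gamma)+2\operatorname{Im}\langle\xi'-\eta k,\theta(R)\xi\rangle .$$
The mixed term is controlled by (6) and (7):
$$\|\xi'-\eta k\|\le\|\theta(S)\xi'-\theta(M)\xi+\Lambda(\gamma)\|\le y+C\|\gamma\|.$$
Applying (4) to $\gamma$, we get
$$\Phi_\theta(\xi,\xi')\ge\frac{\|\gamma\|^2}m-mC^2x^2-m\delta-2xy-2Cx\|\gamma\|+tx^2+ty^2\ge-m\delta .$$
The last step uses $2xy\le x^2+y^2$ and $2Cx\|\gamma\|\le\|\gamma\|^2/m+mC^2x^2$. As $\delta$ is arbitrary, the claim follows.

**Step 4: the completion is not a sum of squares.** Put $\mathbf v=(v,ek)$. Steps 1 and 2, together with (3), show that $\Phi_\pi(\mathbf v)=0$.

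For bounded skew-adjoint operators $T_s$ on $H$, define unitary representations of $\mathbb F$ by $\pi_\tau(s)=\pi(s)\exp(\tau T_s)$, $\tau\in\mathbb R$. Write
$$\pi_\tau(w)=1+\tau W+O(\tau^2).$$
The operator $W$ is skew-adjoint.

Take $\theta=\pi_\tau$. Both $\beta^v-de$ and $\beta^v(w)$ are $O(\tau)$, and the last two terms of $\Phi_\theta(\mathbf v)$ are $O(\tau^2)$. Using (5), and then (3) with $\eta=e$, we find
$$\begin{aligned}\Phi_{\pi_\tau}(\mathbf v)&=Q(\beta^v)+2\omega(e,\beta^v(w))+O(\tau^2)\\&=\omega(e,\pi_\tau(w)e)+O(\tau^2)\\&=i\tau\operatorname{tr}(WY)+O(\tau^2).\end{aligned} \tag{8}$$

Suppose that the image of $P$ is a sum of squares. Then there is a matrix $F$ over $\mathbb C\mathbb F$ such that the entries of $P-F^*F$ lie in the two-sided ideal generated by $w-1$. So there are finitely many rows $u_l,u'_l$ over $\mathbb C\mathbb F$ with
$$\Phi_{\pi_\tau}(\mathbf v)=\|\pi_\tau(F)\mathbf v\|^2+\sum_l\big\langle(\pi_\tau(w)-1)\pi_\tau(u_l)\mathbf v,\ \pi_\tau(u'_l)\mathbf v\big\rangle .$$
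Setting $\tau=0$ gives $\pi(F)\mathbf v=0$. Hence
$$\Phi_{\pi_\tau}(\mathbf v)=\tau\operatorname{tr}(WY_0)+O(\tau^2), \tag{9}$$
where $Y_0$ has finite rank and does not depend on $(T_s)$.

By (8) and (9), the trace class operator $Z=iY-Y_0$ satisfies $\operatorname{tr}(WZ)=0$ for all skew-adjoint $T_s$. By complex linearity this holds for all bounded $T_s$.

Write $a=\pi(a_1)$ and $b=\pi(b_1)$. Varying only $b_1$, or only $a_1$, in the direction $T$ gives respectively
$$W=ab\,(T-a^{-1}Ta)\,(ab)^{-1},\qquad W=ab\,(b^{-1}Tb-T)\,(ab)^{-1}.$$
Thus $(ab)^{-1}Z(ab)$ commutes with $a$ and $b$, and hence so does $Z$. For the second pair of generators the same formulas hold after conjugation by $[a,b]$, which commutes with $Z$. So $Z$ commutes with $\pi(\Gamma)$.

By (c), $Z=0$. Then $Y$ has finite rank, contradicting (c). ∎

## 5. Construction of the data

### 5.1 Two rational families of representations

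Let $\mathcal O$ be the ring of complex rational functions of $x$ with no pole in $[-1,1]\cup\{\infty\}$. For a rational matrix function, put $M^*(x)=M(\bar x)^*$. Set
$$q=\frac35,\qquad h(x)=\frac{1+x\sigma_3}{x+2}.$$
The form $h$ is positive definite on $(-1,1)$, and $h(\infty)=\sigma_3$.

Let $\mathcal D$ be the set of $M\in M_2(\mathbb C(x))$ with $M^*h=h\operatorname{adj}(M)$, where $\operatorname{adj}$ is the adjugate. It is an $\mathbb R(x)$-algebra, closed under inverses when they exist. Its elements satisfy $M^*hM=(\det M)h$. It contains every traceless $M$ for which $hM$ is skew-hermitian.

In particular, $\mathcal D$ contains $i\sigma_3$ and
$$j_0=x\sigma_2+i\sigma_1,\qquad j_1=x\sigma_1-i\sigma_2,$$
because $(1+x\sigma_3)j_0=i(1-x^2)\sigma_1$ and $(1+x\sigma_3)j_1=i(x^2-1)\sigma_2$. We have $j_0^2=j_1^2=x^2-1$. For $\phi_0=2+i\sigma_1$,
$$\phi_0\,j_1(qx)\,\phi_0^{-1}=q\,j_1(x)+\tfrac45\,i\sigma_3\in\mathcal D.$$
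Therefore the matrices
$$A=\frac{5x+3+4j_0}{3x+5},\qquad B_1=\frac{5x+3+4j_1}{3x+5},\qquad B_2(x)=\phi_0B_1(qx)\phi_0^{-1}$$
lie in $\mathcal D\cap SL_2(\mathcal O)$. They satisfy
$$A+A^{-1}=B_1+B_1^{-1}=u(x),\qquad B_2+B_2^{-1}=u(qx),\qquad u(x)=\frac{10x+6}{3x+5}. \tag{10}$$
The Möbius map $u$ sends $[-1,1]$ onto $[-2,2]$.

For $\nu=1,2$, put $c_\nu=[A,B_\nu]$ and $r_\nu=(x+2)^{-1}+c_\nu-c_\nu^{-1}\in\mathcal D$. Then
$$\det r_\nu=(x+2)^{-2}+4-(\operatorname{tr}c_\nu)^2 .$$
On $(-1,1)$ the matrix $c_\nu$ preserves a definite form, so $|\operatorname{tr}c_\nu|\le2$ on $[-1,1]$. Thus $\det r_\nu>0$ there. Also $r_\nu(\infty)=r_\infty$. Hence $r_\nu\in GL_2(\mathcal O)$. Since $r_\nu$ commutes with $c_\nu$, the assignments
$$\rho_\nu:(a_1,b_1,a_2,b_2)\mapsto(A,\ B_\nu,\ r_\nu B_\nu r_\nu^{-1},\ r_\nu Ar_\nu^{-1})$$
define homomorphisms $\Gamma\to SL_2(\mathcal O)$. Both preserve $h$, and both equal $\rho_\infty$ at $x=\infty$.

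Put
$$\phi(x)=r_2(x)\phi_0r_1(qx)^{-1}\in GL_2(\mathcal O),\qquad \phi^\dagger(x)=h(qx)^{-1}\phi^*(x)h(x)\in M_2(\mathcal O).$$
Then $\phi(x)\,\rho_1(a_2)(qx)=\rho_2(a_2)(x)\,\phi(x)$. Taking adjoints shows that $\phi^\dagger$ intertwines the same two matrices in the opposite direction.

### 5.2 Bending

Fix the sign from Lemma 3 and the corresponding $\varepsilon$ from Lemma 2. Choose $y_0\ge2$ so large that on $[y_0,\infty)$ the functions $h$ and $\rho_\nu(s)$, $s\in\mathcal S$, have no poles and are within $\varepsilon/2$ of their values at $\infty$.

Choose a real polynomial $f_0$ with no zeros in $[-1,1]$ which vanishes to high order at $4/3$, at $y_0$, and at the real poles of $\phi$ and $\phi^\dagger$. For a small $\delta>0$, put $f=\delta f_0/(1+x^2)^{\deg f_0}$ and
$$\Delta=f\begin{pmatrix}0&-\phi^\dagger\\ \phi&0\end{pmatrix},\qquad z=(1+\Delta)(1-\Delta)^{-1}=\begin{pmatrix}z_{11}&z_{12}\\z_{21}&z_{22}\end{pmatrix}.$$
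The rational matrix function $z$ has the following properties.

* It has no pole on $\mathbb R\cup\{\infty\}$, and it tends to $1$ uniformly there as $\delta\to0$.
* $z(4/3)=z(y_0)=1$.
* For real $x$, it preserves the form $h(qx)\oplus h(x)$ and commutes with $\rho_1(a_2)(qx)\oplus\rho_2(a_2)(x)$, wherever these are defined.
* The block $z_{21}=2f\phi(1+f^2\phi^\dagger\phi)^{-1}$ is invertible at every point of $[-1,1]$.

Consider the sets
$$X_H=\{\tfrac45q^l:l\ge0\},\qquad X_K=\{y_0q^{-l}:l\ge0\}.$$
Let $H$ and $K$ be the spaces of square-summable functions $F=(F_1,F_2)$ on $X_H$ and $X_K$ respectively, with values in $\mathbb C^2\oplus\mathbb C^2$. Give $H$ the inner product defined by the weight $h\oplus h$, which is equivalent to the standard one. Give $K$ the standard inner product, and let $J$ be multiplication by $\pm(h\oplus h)$, with the sign fixed above.

On either space define the following operators. Let $\mathcal M(s)$ be multiplication by $\rho_1(s)\oplus\rho_2(s)$. Let $\mathcal X(F_1,F_2)=(F_2,F_1)$. Define $\mathcal Z$ by
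$$\begin{aligned}(\mathcal ZF)_1(x)&=z_{11}(x/q)F_1(x)+z_{12}(x/q)F_2(x/q),\\(\mathcal ZF)_2(x)&=z_{21}(x)F_1(qx)+z_{22}(x)F_2(x).\end{aligned}$$
Terms that refer to a point outside the domain have coefficient zero, because $z(4/3)=z(y_0)=1$. Thus $\mathcal Z$ applies $z(x)$ to each pair $(F_1(qx),F_2(x))$. It fixes the one unpaired component, which is $F_1(4/5)$ in $H$ and $F_2(y_0)$ in $K$.

All these operators are bounded and invertible, and they preserve the form defined by $h\oplus h$. Moreover, $\mathcal X$ commutes with $\mathcal M(a_1)$, and $\mathcal Z$ commutes with $\mathcal M(a_2)$. A commutator $[a,b]$ is unchanged when $b$ is multiplied on the right by an element commuting with $a$. Therefore
$$(a_1,b_1,a_2,b_2)\mapsto\big(\mathcal M(a_1),\ \mathcal M(b_1)\mathcal X,\ \mathcal M(a_2),\ \mathcal M(b_2)\mathcal Z\big)$$
defines a unitary representation $\pi$ on $H$ and an indefinite representation $(\rho,J)$ on $K$.

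Write $K=\mathbb C^2\otimes(\ell^2(X_K)\oplus\ell^2(X_K))$. Let $U$ be the unitary representation of $\Gamma$ on the second factor in which $b_1$ swaps the two summands and the other generators act trivially. Fix $\delta$ so small that $\|\rho(s)-\rho_\infty(s)\otimes U(s)\|<\varepsilon$ for all $s\in\mathcal S$. By Lemmas 2 and 3, $(\rho,J)$ is coercive.

### 5.3 The Cauchy transform

Let $\alpha$ be a positive integer, to be chosen large below. Define $\mathcal C:H\to K$ by
$$(\mathcal CF)(y)=\sum_{x\in X_H}\kappa(x,y)F(x),\qquad \kappa(x,y)=\Big(\frac xy\Big)^{\alpha}\frac y{y-x}.$$
This operator is Hilbert–Schmidt, since $|\kappa(x,y)|\le2(x/y)^\alpha$ on $X_H\times X_K$. Note that $\kappa(qx,qy)=\kappa(x,y)$.

Let $\mathcal O_K$ consist of the functions in $\mathcal O$ with no pole in $[y_0,\infty)$. Let $\mathcal R\subset K$ be the space of restrictions to $X_K$ of functions in $y^{-\alpha}\mathcal O_K^4$. We now verify the assumptions of Proposition 4.

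**Verification of (a).** The matrix entries of $\mathcal M(s)$, $\mathcal X$ and $\mathcal Z$ are scalar operators of the form
$$(TF)(x)=g(x)F(q^lx),\qquad l\in\{0,\pm1\},\quad g\in\mathcal O_K,$$
where $g(4/3)=g(y_0)=0$ if $l=1$. Let $\mathbf 1_{x'}$ be the indicator function of $x'\in X_H$, and put $x=q^{-l}x'$. Homogeneity of $\kappa$ gives
$$\big((T\mathcal C-\mathcal CT)\mathbf 1_{x'}\big)(y)=\kappa(x,y)\big(g(y)-g(x)\big)=x^\alpha y^{-\alpha}\cdot y\,\frac{g(y)-g(x)}{y-x}.$$
The two vanishing conditions make this formula valid in the boundary cases $x=4/3$ and $y=y_0$.

Let $g_0$ be the reduced denominator of $g$. The right side is $y^{-\alpha}/g_0(y)$ times a polynomial in $y$ of degree at most $\deg g_0$. These functions form a finite-dimensional space that does not depend on $x'$.

Hence, for $T\in\{\mathcal M(s),\mathcal X,\mathcal Z\}$, the operator $T\mathcal C-\mathcal CT$ has finite rank and range in $\mathcal R$. Since $\mathcal M(s)\mathcal R\subset\mathcal R$, the Leibniz rule gives the same conclusion for $\rho(s)\mathcal C-\mathcal C\pi(s)$.

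Let $N$ be the $\mathbb C\Gamma$-submodule generated by the ranges of these four operators and by the vectors $y^{-\alpha}\mathbf e_i$, where $\mathbf e_1,\dots,\mathbf e_4$ is the standard basis of $\mathbb C^2\oplus\mathbb C^2$. Then (a) holds, and $N$ is generated by finitely many elements of $N\cap\mathcal R$.

**Verification of (b).** Let $\theta$ be a unitary representation of $\Gamma$, and let $\psi:N\to L$ be linear and equivariant. Put $\xi_i=\psi(y^{-\alpha}\mathbf e_i)$. Applying the inverse of the Möbius map $u$ to $\theta(a_1+a_1^{-1})$ gives a self-adjoint operator $\mathsf x$ with spectrum in $[-1,1]$.

We claim that for $F=y^{-\alpha}\sum_if_i\mathbf e_i\in N\cap\mathcal R$,
$$\psi(F)=\sum_if_i(\mathsf x)\xi_i. \tag{11}$$
Indeed, write $f_i=p_i(u)/p_0(u)$ with polynomials $p_i$, where $p_0$ has no zero in $[-2,2]$. By (10), $\rho(a_1+a_1^{-1})$ is multiplication by $u$. Equivariance gives
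$$p_0(u(\mathsf x))\psi(F)=\sum_ip_i(u(\mathsf x))\xi_i,$$
and $p_0(u(\mathsf x))$ is invertible. This proves (11).

Put $G_1(y)=\rho_1(b_2)(y)\,z_{11}(y/q)$ and $G_2(y)=\rho_2(b_2)(y)\,z_{21}(y)$. For $c\in\mathbb C^2$,
$$\begin{aligned}\rho(b_1)(y^{-\alpha}c,0)&=y^{-\alpha}\,(0,\ B_2c),\\ \rho(b_2)(y^{-\alpha}c,0)&=y^{-\alpha}\,(G_1c,\ q^{-\alpha}G_2c).\end{aligned}$$
Form the columns $\Xi_1=(\xi_1,\xi_2)^{\mathsf T}$ and $\Xi_2=(\xi_3,\xi_4)^{\mathsf T}$. By (11),
$$\theta(b_1)\Xi_1=B_2^{\mathsf T}(\mathsf x)\Xi_2,\qquad \theta(b_2)\Xi_1=G_1^{\mathsf T}(\mathsf x)\Xi_1+q^{-\alpha}G_2^{\mathsf T}(\mathsf x)\Xi_2 .$$
The matrices $B_2$, $G_1$ and $G_2^{-1}$ are bounded on $[-1,1]$ and do not depend on $\alpha$. Hence
$$\|\Xi_1\|\le C_1\|\Xi_2\|,\qquad \|\Xi_2\|\le C_2\,q^\alpha\|\Xi_1\|,$$
with $C_1,C_2$ independent of $\alpha$, $\theta$ and $\psi$.

Fix $\alpha$ with $C_1C_2q^\alpha<1$. Then all $\xi_i$ vanish. By (11), $\psi$ vanishes on a generating set of $N$, so $\psi=0$.

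**Verification of (c).** Let $F\in H$ be nonzero and finitely supported, with values in $\mathbb C\mathbf e_1$. The functions $\kappa(x,\cdot)$ have distinct nonzero poles, so $\mathcal CF$ is the restriction of a nonzero rational function. Since $X_K$ is infinite,
$$\langle YF,F\rangle=\pm\sum_{y\in X_K}\frac{1+y}{2+y}\,\|(\mathcal CF)(y)\|^2\ne0 .$$
Thus $Y$ is injective on an infinite-dimensional subspace, and so has infinite rank.

Now let $Z$ be compact and commute with $\pi(\Gamma)$. By taking real and imaginary parts, we may assume $Z=Z^*$. Let $H_{\nu,x}\cong\mathbb C^2$ be the space of functions supported at $x$ in the $\nu$-th component. By (10), these spaces are the joint eigenspaces of $\pi(a_1+a_1^{-1})$ and $\pi(a_2+a_2^{-1})$. So $Z$ preserves each of them.

The operator $\pi(b_1)$ maps $H_{1,x}$ onto $H_{2,x}$. The block of $\pi(b_2)$ from $H_{1,qx}$ to $H_{2,x}$ is the invertible matrix $G_2(x)$. Consequently the restrictions of $Z$ to all the spaces $H_{\nu,x}$ are similar. There are infinitely many of these spaces, so compactness forces the common eigenvalues to be zero. Hence $Z=0$.

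Proposition 4 now gives:

**Theorem 5.** *Some positive matrix over $\mathbb C\Gamma$ is not a sum of squares.*

## 6. Proofs of the main results

For a subgroup $G'\le G$, let $\mathsf E:\mathbb CG\to\mathbb CG'$ be restriction of coefficients. The next lemma is standard; compare [SS].

**Lemma 6.** *Let $G'\le G$ have finite index. If every positive matrix over $\mathbb CG'$ is a sum of squares, the same holds over $\mathbb CG$.*

*Proof.* Let $\mathbf t=(t_1,\dots,t_n)$ be a row of left coset representatives. The formula $\iota(a)_{ij}=\mathsf E(t_i^{-1}at_j)$ defines a unital $*$-homomorphism $\mathbb CG\to M_n(\mathbb CG')$, and $\mathbf t\,\iota(a)\,\mathbf t^*=na$.

If $P$ is positive, so is $\iota(P)$, where $\iota$ is applied entrywise. A factorization $\iota(P)=F^*F$ then gives $nP=(1\otimes\mathbf t)F^*F(1\otimes\mathbf t)^*$. ∎

**Proof of Theorem A.** Passing to the orientation cover if necessary, we see that $G$ contains the fundamental group $\Gamma'$ of a closed orientable surface of genus at least two. This group embeds in $\Gamma$ with finite index. By Theorem 5 and Lemma 6, there is a positive matrix $P$ over $\mathbb C\Gamma'$ which is not a sum of squares.

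*Real coefficients.* Write $P=P'+iP''$ with $P',P''$ over $\mathbb R\Gamma'$. The matrix $\bar P=P'-iP''$ is positive, as one sees by using conjugate representations. A constant unitary conjugates $P\oplus\bar P$ to
$$\begin{pmatrix}P'&-P''\\P''&P'\end{pmatrix}.$$
A diagonal corner of a sum of squares is a sum of squares. So we may assume $P\in M_n(\mathbb R\Gamma')$.

*Reduction to a single element.* Choose $g_1,\dots,g_n\in\Gamma'$ that freely generate a free subgroup $\Gamma_0$. Let $\mathbf g$ be the column with entries $g_i-1$, and put $p=\mathbf g^*P\mathbf g$. Then $p\in\mathbb R\Gamma'$ is positive.

Suppose that $p=\sum_lf_l^*f_l$ with $f_l\in\mathbb C\Gamma'$. Each $g_i-1$ annihilates the indicator function of the trivial coset in $\ell^2(\Gamma'/\Gamma_0)$, and hence so does each $f_l$. The annihilator of this vector is $\sum_i\mathbb C\Gamma'(g_i-1)$. Thus the column $(f_l)$ equals $F\mathbf g$ for some matrix $F$, and
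$$\mathbf g^*(P-F^*F)\,\mathbf g=0 .$$
A relation $\sum_ix_i(g_i-1)=0$ defines a finitely supported cycle in the graph on $\Gamma'$ with edges $g\to gg_i$. This graph is a forest, so all $x_i$ vanish. We may therefore cancel $\mathbf g$ on the right and, after taking adjoints, cancel it again. This gives $P=F^*F$, a contradiction.

*Passing to $G$.* The element $p$ is positive in every unitary representation of $G$. Suppose that $p=\sum_lf_l^*f_l$ in $\mathbb CG$. Write $f_l=\sum_tt f_{l,t}$, where $t$ runs over left coset representatives of $\Gamma'$ and $f_{l,t}\in\mathbb C\Gamma'$. Restricting coefficients to $\Gamma'$ gives $p=\sum_{l,t}f_{l,t}^*f_{l,t}$, which we have just excluded. ∎

**Proof of Corollary B.** Positive matrices are sums of squares over $\mathbb C\mathbb Z^2$ [DKMV, Theorem 1.1] and over the group algebras of finitely generated free groups [JKLM, Theorem 1.1]. By Lemma 6, every group containing one of these groups with finite index has the SOS property. This gives the "if" statements.

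The remaining assertions follow from Theorem A and three known facts.

* A finitely generated Fuchsian group is virtually free or virtually a closed hyperbolic surface group.
* A finitely generated Coxeter group is virtually free or contains the fundamental group of a closed orientable surface of positive genus [GLR]. If the group is word-hyperbolic, that genus is at least two.
* The fundamental group of a closed hyperbolic 3-manifold contains a closed hyperbolic surface group [KM]. ∎

**Proof of Corollary C.** Let $D$ be the support of the element $p$ from Theorem A. The sums of squares of elements supported in $D'$ form a convex cone in a finite-dimensional space. This cone is closed, because the coefficient of the identity equals the trace of the Gram matrix.

The cone does not contain $p$. So there is a hermitian linear functional $\varphi$ on the span of $D'^{-1}D'$ which is nonnegative on the cone and has $\varphi(p)<0$. Its kernel on $D'\times D'$ is positive semidefinite. Every positive definite function on $G$ is nonnegative on $p$, and therefore differs from $\varphi$ somewhere on $D$. ∎
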